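\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\setlist[enumerate,1]{label=(\arabic*)}
\numberwithin{equation}{section}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Robust transitivity with isometric center]{Robust transitivity of accessible diffeomorphisms with isometric center}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a mixing and accessible partially hyperbolic diffeomorphism with homogeneous isometric center, of any dimension $c$, is $C^{c+6}$-robustly transitive. Examples are time-one maps of frame flows of closed hyperbolic manifolds and partially hyperbolic semisimple translations on compact quotients of simple Lie groups.
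\end{abstract}
\maketitle

\section{Introduction}
This paper is about the persistence of dense orbits in systems with no hyperbolicity in the center direction. We first recall the notions involved. Let $M$ be a closed connected manifold. A diffeomorphism $f$ of $M$ is \emph{$C^r$-robustly transitive} if every diffeomorphism $C^r$-close to $f$ has a dense orbit. It is \emph{partially hyperbolic} if it has a dominated splitting
\[
TM=E^s\oplus E^c\oplus E^u
\]
into non-trivial bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. These two bundles are tangent to invariant foliations $W^s$ and $W^u$. An \emph{$su$-path} is a finite concatenation of arcs, called \emph{legs}, each lying in a leaf of $W^s$ or $W^u$. If any two points are joined by an $su$-path, then $f$ is \emph{accessible}.

The motivation comes from stable ergodicity. Time-one maps of geodesic and frame flows, compact group extensions of Anosov maps and translations of homogeneous spaces remain ergodic under volume-preserving perturbations when they are accessible \cite{GPS94,BW99,PS00,BP03}. A general perturbation destroys the invariant volume, and the question is whether it can also destroy transitivity, for instance by creating an attractor. For geodesic flows this question goes back to \cite{GPS94}. It was raised again for geodesic flows and nilmanifold automorphisms in \cite{RRU07}; see \cite{TZ26} for its history.

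The usual sources of robust transitivity, such as blenders \cite{BD96} and the criterion of \cite{PuS06}, require expansion or contraction along the center, and the systems above have none. The recent results of \cite{CP26} concern $C^1$-open and dense sets, and so do not decide the question for a given map. In fact, Shi \cite{S14} showed that the partially hyperbolic automorphisms of Heisenberg nilmanifolds, which are accessible, are not $C^1$-robustly transitive. In the positive direction, Tsujii and Zhang \cite{TZ26} proved that the time-one map of a generic volume-preserving Anosov flow in dimension three is $C^r$-robustly transitive for large $r$. To our knowledge, no result of this kind was available for an accessible system with isometric center of dimension two or more.
\smallskip

Here we treat all the classes above at once, in every dimension and with no genericity assumption. We say that a $C^\infty$ partially hyperbolic diffeomorphism $f$ has \emph{homogeneous isometric center} if there is a smooth, locally free right action of a connected Lie group $G$ on $M$, whose orbits have tangent bundle $E^c$, such that
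\[
f(y\cdot t)=f(y)\cdot\alpha(t)\qquad (y\in M,\ t\in G),
\]
where $\alpha$ is an automorphism of $G$ preserving an inner product on the Lie algebra. Our main result is the following.

\begin{mainthm}\label{thm-main}
Let $f$ be a partially hyperbolic diffeomorphism with homogeneous isometric center of dimension $c$. If $f$ is topologically mixing and accessible, then $f$ is $C^{c+6}$-robustly transitive.
\end{mainthm}

\begin{maincor}\label{cor-main}
The following maps are $C^r$-robustly transitive for some finite $r$.
\begin{enumerate}
\item The translation $\Gamma h\mapsto\Gamma ha$ of $\Gamma\backslash H$, where $H$ is a connected simple Lie group with finite center, $\Gamma$ is a cocompact lattice, and $\mathrm{Ad}(a)$ is diagonalizable over $\mathbb C$ with an eigenvalue off the unit circle.
\item Every smooth accessible principal extension, by a compact connected Lie group, of a volume-preserving Anosov diffeomorphism or of the time-one map of a volume-preserving Anosov flow.
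\end{enumerate}
\end{maincor}

The first item contains the time-one map of the frame flow of any closed oriented hyperbolic manifold. It also contains the action of any positive diagonal matrix other than the identity on a compact quotient of $\mathrm{SL}(n,\mathbb R)$. The second contains the frame flows in variable negative curvature whose time-one maps are accessible, see \cite{BP03}. Theorem~\ref{thm-main} also applies to the Heisenberg automorphisms, so by \cite{S14} it is false in the $C^1$ topology. We prove only transitivity, whereas \cite{TZ26} also obtains strong statistical properties in its setting.

Two questions are left open by our proof. The first concerns the number $c+6$, which we have not tried to optimize.

\begin{question}
Does Theorem~\ref{thm-main} hold in a topology independent of $c$?
\end{question}

The second concerns the isometry assumption, which is needed for the uniform constant in Lemma~\ref{lem-average}.

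\begin{question}
Does Theorem~\ref{thm-main} hold if the eigenvalues of $D\alpha$ are only assumed to have modulus one?
\end{question}

We end with the idea of the proof and the plan of the paper. Barrientos, Kiriki, Nakano, Raibekas and Soma \cite{BKNRS20} obtain historic behavior by steering a piece of unstable manifold. It makes a prescribed visit, and is then held for as long as desired in a strictly invariant family of discs in the sense of \cite{BBD16}. Our proof of recurrence also involves steering. No blender is available here. We put weights on the unstable discs and find a strictly invariant family of \emph{distributions of weights}. Accessibility replaces center hyperbolicity: it allows us to remove irregularities of the distribution at every scale. Strict invariance leaves room to send a fixed mass through a given open set at each step, and so some orbit visits that set twice.

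In Section~\ref{S2} we define the weighted families. The way we measure their regularity is inspired by atomic decompositions \cite{FJ85} and anisotropic norms \cite{BKL02}. Paying for polynomial losses with derivatives near an isometric system is familiar from \cite{DK07}. Section~\ref{S3} contains the key result, Theorem~\ref{thm-key}, which says that perturbations of $f$ have no wandering points. In Section~\ref{S4} we verify its hypothesis and deduce Theorem~\ref{thm-main} from a theorem of Brin.

\section{Weighted families of discs}\label{S2}
Let $f$ be topologically mixing with homogeneous isometric center, and put $k=c+2$. We consider $g$ in a $C^{c+6}$-neighborhood $\mathcal U$ of $f$, which will be shrunk finitely many times. The letter $C$ denotes constants that do not depend on $g\in\mathcal U$ or on the parameters $\eta,\delta,\delta_0,\varepsilon$ below. We write $o(1)$ for quantities that tend uniformly to zero as $\mathcal U$ shrinks.

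Take a metric and $\lambda<1$ such that $\|Dg|_{E^s}\|\leq\lambda$ and $\|Dg^{-1}|_{E^u}\|\leq\lambda$. Let $d^s$ be the distance in stable leaves. After scaling the metric, we may assume that unit discs in strong leaves are local leaves and that
\begin{equation}\label{eq:compare}
d^s(z,z')\leq 2d(z,z')\quad\text{whenever } d^s(z,z')\leq\|Dg^{-1}\|.
\end{equation}
Identify the Lie algebra of $G$ with $\mathbb R^c$, and let $B(a)$ be the ball of radius $a$ about $0$. After scaling the inner product, we identify $B(100)$ with a small neighborhood of the identity by the exponential map, and assume that the group law is very close to addition there. Thus $\alpha$ is an orthogonal linear map.

For each $t\in G$ the sequence $\alpha^n(t)$, $n\in\mathbb Z$, is bounded. Hence $y\mapsto y\cdot t$ preserves exponential convergence of $f$-orbits, and so permutes the strong leaves of $f$. In particular the strong holonomies of $f$ between center leaves have the form $y\cdot t\mapsto y'\cdot t$.

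\subsection{Slides and moves}
The center foliation of $f$ is smooth. Since $Df$ is isometric along it, nearby maps are normally hyperbolic and center bunched to any prescribed order. We use the following standard consequences, see \cite[\S\S6--7]{HPS77}, \cite{PSW97} and \cite{W13}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The map $g$ has invariant foliations $W^c$, $W^{cs}$, $W^{cu}$, with $W^{cs}$ subfoliated by $W^c$ and $W^s$, and $W^{cu}$ by $W^c$ and $W^u$. All local leaves converge to those of $f$ as $g\to f$. Writing local center leaves as graphs over those of $f$ gives charts $\kappa_y:B(100)\to W^c(y)$ with $\kappa_y(0)=y$ and $\kappa_y(v)=y\cdot v+o(1)$ in $C^{k+1}$.
\item\label{P2} If $y'$ lies in a local strong leaf of $y$, then the strong holonomy from $W^c(y)$ to $W^c(y')$, read in $\kappa_y$ and $\kappa_{y'}$, is $\mathrm{id}+o(1)$ in $C^{k+1}(B(50))$.
\item\label{P3} The local holonomies of $W^s$ and $W^u$ are H\"older continuous, uniformly in $g$.
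\end{enumerate}
The $C^{k+1}$ convergence follows by interpolation from $C^0$ convergence and uniform $C^{k+2}$ bounds.

Fix a small $\varrho>0$. Transport $\kappa_y(B(50))$ by stable holonomy to the center leaves through the points of $W^s_\varrho(y)$. We call the resulting discs \emph{plaques}, and the one through $y$ the \emph{central plaque}. Their union $\Sigma_y\subset W^{cs}(y)$ is a transversal to $W^u$, and we think of its points as local unstable discs. It carries a coordinate $v\in B(50)$ which is constant along local stable leaves. Points with the same coordinate are at stable distance at most $1$.

The map $g^n$ sends plaques of $\Sigma_y$ to plaques of $\Sigma_{g^n(y)}$ and acts on the coordinate by
\[
g^n_y=\kappa_{g^n(y)}^{-1}\circ g^n\circ\kappa_y,
\]
as long as the intermediate coordinates stay in $B(50)$. By \ref{P1},
\begin{equation}\label{eq:onestep}
g^1_y(0)=0,\qquad g^1_y=\alpha+o(1)\quad\text{in } C^{k+1}.
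\end{equation}

Fix $0<\zeta\ll\varrho$ with $\zeta<1/100$. Let $\Sigma'_y$ be the part of $\Sigma_y$ with $|v|\leq10$ on the plaques through $W^s_\zeta(y)$. If $y$ lies within $\zeta$ of $\Sigma'_{y'}$, the local unstable holonomy maps $\Sigma'_y$ into $\Sigma_{y'}$ and moves points by unstable distance at most $1$. We call this map a \emph{slide}. By \ref{P1} and \ref{P2}, it sends plaques into plaques by maps which, together with their inverses, have $C^{k+1}$ norm at most $C$. A change of transversal within one local leaf of $W^{cs}$ is a slide of length zero.

\begin{lem}\label{lem-move}
Given $\varepsilon>0$, the following holds for every large $N$ if $\mathcal U$ is small enough, depending on $N$. For all $y,y'\in M$ and $t\in B(8)$ there is a map $T:\Sigma'_y\cap\{|v|\leq6\}\to\Sigma_{y'}$, composed of a slide, $g^N$ and a slide, such that:
\begin{enumerate}
\item the coordinate map of $g^N$ and its inverse have $C^{k+1}$ norm at most $C$;
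\item on each plaque, $T$ is uniformly $\varepsilon$-close to $v\mapsto t\cdot\alpha^N(v)$;
\item the image plaques are within stable distance $\varepsilon$ of the central plaque.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\varepsilon'\ll\varepsilon$. By mixing and compactness, for every large $N$ and all $y,y',t$ there is a point $z$ within $\varepsilon'$ of $y$ such that $f^N(z)$ is within $\varepsilon'$ of $y'\cdot t$. Slide to $\Sigma_z$, apply $g^N$, and slide to $\Sigma_{y'}$. By \eqref{eq:onestep}, $g^N_z\to\alpha^N$ in $C^{k+1}$ as $g\to f$. As $\varepsilon'\to0$ and $g\to f$, the two slides tend to $v\mapsto v$ and $v\mapsto t\cdot v$. Finally, $g^N$ contracts stable distances by $\lambda^N$.
\end{proof}

We call $T$ a \emph{move}. The moves with $t=0$, $\varepsilon=\zeta/2$ and one fixed $N$ are called \emph{standard}.

\subsection{Atoms and dipoles}
For a function $\varphi$ on $\mathbb R^c$ and $0<\delta\leq1$, put
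\[
|\varphi|_\delta=\max_{0\leq j\leq k}\delta^j\|D^j\varphi\|_\infty .
\]
The exponent $\theta>0$ in the next definition is fixed in the proof of Lemma~\ref{lem-operations}.

\begin{definition}[Atoms and dipoles]
Let $\varphi$ be a $C^k$ function supported in a ball of radius $\delta\leq1$, and let $L,L'$ be plaques of one transversal.
\begin{enumerate}
\item The signed measure $\varphi\,dv$ on $L$ is an \emph{atom} of scale $\delta$. Its \emph{cost} is $\delta^{-1}|\varphi|_\delta$.
\item The measure $\varphi\,dv$ on $L$ minus the measure $\varphi\,dv$ on $L'$ is a \emph{dipole} of scale $\delta$. It has \emph{age} $\tau\in\{0,1,2,\dots\}$ if $d^s(g^{-\tau}(z),g^{-\tau}(z'))\leq1$ whenever $z\in L$ and $z'\in L'$ have the same coordinate in $\operatorname{supp}\varphi$. Its \emph{cost} is then $\lambda^{\theta\tau}\delta^{-2}|\varphi|_\delta$.
\end{enumerate}
A signed measure \emph{has cost $(a,b)$} if it is the sum of a series of atoms of total cost at most $a$ and dipoles of total cost at most $b$, converging absolutely in total variation. We abbreviate cost $(a,a)$ to cost $a$.
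\end{definition}

Every dipole has age $0$. We call the atoms and dipoles of a series its \emph{terms}, and we apply all operations term by term. Absolute convergence will always be preserved. Indeed, the total variation of an atom is at most $C$ times its cost, new dipoles are made from atoms, and old dipoles are only split and transported.

By a partition of unity, a function $\varphi$ supported in a ball of radius $A\delta$, $A\geq1$, is a sum of $CA^c$ functions supported in balls of radius $\delta$, each with norm at most $C|\varphi|_\delta$. We use this without comment. Put $\gamma=1/(2c+3)$.

\begin{lem}\label{lem-small}
Let $\psi$ be supported in a ball of radius $A\delta$, with $|\psi|_\delta\leq m$. Suppose that
\[
\Big|\int\Phi\,\psi\,dv\Big|\leq\varepsilon\, m\,\delta^{c+1}\Lip(\Phi)
\]
for every Lipschitz function $\Phi$. Then $\psi\,dv$ is a sum of atoms of scale at most $\delta$, supported within $\delta/100$ of $\operatorname{supp}\psi$, of total cost at most $CA^c\varepsilon^\gamma m/\delta$.
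\end{lem}
\begin{proof}
Rescale so that $\delta=m=1$. Let $K$ be a smooth function supported in $B(1/100)$, with integral one and vanishing moments of orders $1,\dots,k$. Put $K_j(v)=2^{jc}K(2^jv)$ for $j\geq0$ and $K_{-1}=0$. Then $\psi=\sum_{j\geq0}\psi_j$ with $\psi_j=\psi*(K_j-K_{j-1})$. Taylor's formula and the hypothesis give
\[
|\psi_j|_{2^{-j}}\leq C\min\{2^{-jk},\ \varepsilon2^{j(c+1)}\}.
\]
Cut $\psi_j$ into $CA^c2^{jc}$ atoms of scale $2^{-j}$. Since $k=c+2$, the total cost is at most
\[
CA^c\sum_{j\geq0}\min\{2^{-j},\ \varepsilon2^{j(2c+2)}\}\leq CA^c\varepsilon^\gamma. \qedhere
\]
\end{proof}

A \emph{weight} on a transversal is a real function of the coordinate $v$.

\begin{lem}\label{lem-operations}
Let $A\geq1$ and $0<\ell\leq1$.
\begin{enumerate}
\item Let $\vartheta$ be a weight supported in a ball of radius $A\ell$, with $|\vartheta|_\ell\leq1$. Multiplication by $\vartheta$ turns a term of scale $\delta$ into terms of the same kind and of scale $\min\{\delta,\ell\}$. It multiplies the cost by at most $C$ if $\delta\leq\ell$, and by at most $CA^c\ell^{-2}$ in general.
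\item Suppose that $g^n_y$ is defined on a ball containing the support of a term, and that it and its inverse have $C^{k+1}$ norm at most $A$. Then $g^n$ turns the term into terms of the same kind and scale. It multiplies the cost by at most $CA^C$ for an atom, and by at most $CA^C\lambda^{\theta n}$ for a dipole.
\item A slide turns an atom of cost $a$ into atoms of the same scale and total cost at most $Ca$. It turns a dipole of scale $\delta$ and cost $b$ into a measure of cost $(Cb,Cb)$, whose terms have scale at most $\delta$ and lie, in the coordinate $v$, within $\delta/100$ of the image of the support.
\end{enumerate}
\end{lem}
\begin{proof}
Items (1) and (2) and the first part of (3) follow from the Leibniz and chain rules, and from the fact that $g^n$ adds $n$ to the age.

Consider a dipole with density $\varphi$ and age $\tau$ on $L,L'$. The slide maps these plaques into $\hat L,\hat L'$ by coordinate maps $H,H'$. The image is the dipole with density $H_*\varphi$ on $\hat L,\hat L'$, plus the density $\psi=H_*\varphi-H'_*\varphi$ on $\hat L'$.

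Let $z\in L$ and $z'\in L'$ have the same coordinate $v\in\operatorname{supp}\varphi$, and let $\hat z,\hat z'$ be their images. Since $d^s(z,z')\leq\lambda^\tau$, property \ref{P3} gives a uniform $\theta_0>0$ such that $d(\hat z,\hat z')$ and $|H(v)-H'(v)|$ are at most $d_\tau=C\lambda^{\theta_0\tau}$. We set $\theta=\gamma\theta_0$. Then $\psi\,dv$ is a sum of atoms of total cost at most
\[
C(d_\tau/\delta)^\gamma\delta^{-1}|\varphi|_\delta\leq C\lambda^{\theta\tau}\delta^{-2}|\varphi|_\delta .
\]
For $d_\tau\leq\delta$ this is Lemma~\ref{lem-small}. For $d_\tau>\delta$ it follows by estimating the two summands of $\psi$ separately.

It remains to see that the age drops by at most a constant. We may assume that $\tau$ is large. Let $\hat z''\in\hat L'$ have the same coordinate as $\hat z$. Its center distance from $\hat z'$ is at most $Cd_\tau$. Going from $\hat z$ to $\hat z''$ through $z,z',\hat z'$, and using \eqref{eq:onestep} for the center arc, we get
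\[
d(g^{-j}(\hat z),g^{-j}(\hat z''))\leq2\lambda^j+\lambda^{\tau-j}+C(1+o(1))^j\lambda^{\theta_0\tau}\qquad(0\leq j\leq\tau).
\]
For a suitable constant $C_0$ this is less than $1/2$ when $C_0\leq j\leq\tau-C_0$. The distance is also less than $1/2$ for $j\leq C_0$, because $d(\hat z,\hat z'')\leq Cd_\tau$. By \eqref{eq:compare} and induction on $j$, the stable distance is at most $1$ for all $j\leq\tau-C_0$.
\end{proof}

\subsection{Steering and covering}
Fix $x\in M$, and write $\Sigma=\Sigma_x$ and $\Sigma^*=\Sigma'_x\cap\{|v|\leq4\}$. Fix a probability measure $\rho$ on the central plaque whose density is smooth, supported in $B(2)$ and positive on $\overline{B(1)}$. It is a finite sum of atoms of scale $1$.

\begin{definition}[Steering]
A positive measure is \emph{steered} to another if the second is obtained from the first by repeatedly splitting with non-negative weights of sum one, sliding, and applying $g$, and finally adding the resulting branches. There may be countably many branches. Each branch consists of finitely many operations, applies $g$ at least once, and never has more than two slides without an application of $g$ between them.
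\end{definition}

Steering preserves mass. It can be seen as a random motion of points, in which the weights are the probabilities of the choices.

\begin{definition}[Strictly invariant family]
Let $\mathcal D_\eta$ be the set of probability measures $\rho+e$, where $e$ has cost $(\eta,\eta^2)$ with all terms supported in $\Sigma^*$. This family is \emph{strictly invariant} if each member can be steered to a member $\rho+e'$ for which $e'$ has cost $(\eta/2,\eta^2/2)$.
\end{definition}

The next lemma plays the role of the covering property of a blender. It takes care of all scales above a given one.

\begin{lem}\label{lem-average}
Let $\delta_0,\varepsilon\in(0,1)$. If $\mathcal U$ is small enough, there is a linear operator $\mathcal A$ on signed measures on $\Sigma^*$, acting on positive measures by steering, with the following properties for every term $\chi$ of cost $a$.
\begin{enumerate}
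\item If $\chi$ is an atom, then $\mathcal A\chi$ is a sum of atoms of the same scale and total cost at most $Ca$.
\item If $\chi$ is a dipole, then $\mathcal A\chi$ has cost $(Ca,\varepsilon a)$.
\item If $\chi$ is an atom of scale at least $\delta_0$, then $\mathcal A\chi-\chi(\Sigma)\rho$ has cost $\varepsilon a$.
\end{enumerate}
All resulting terms lie in $\{|v|\leq3\}$, on plaques within $\zeta/2$ of the central one. The constant $C$ does not depend on $\delta_0$ or $\varepsilon$.
\end{lem}
\begin{proof}
Write $\rho=\tilde\rho(t)\,dt$, where $dt$ is a right Haar measure. For every $v\in B(5)$, the measure $\tilde\rho(t\cdot v)\,dt$ is a probability on $B(8)$, and its image under $t\mapsto t\cdot v$ is $\rho$. Approximate $dt$ on $B(8)$ by a fine Riemann sum with points $t_i$ and masses $p_i$. Then $Z(v)=\sum_ip_i\tilde\rho(t_i\cdot v)$ is close to $1$ in $C^k(B(5))$.

Let $T_i$ be moves from $\Sigma$ to $\Sigma$ with $t=t_i$, with a common large $N$ and a very small error in Lemma~\ref{lem-move}. Define
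\[
\vartheta_i(v)=\frac{p_i\,\tilde\rho(t_i\cdot\alpha^N(v))}{Z(\alpha^N(v))},
\qquad
\mathcal A\mu=\sum_i(T_i)_*(\vartheta_i\mu).
\]
The weights $\vartheta_i$ have sum one on $B(5)$. Since $\alpha^N$ is orthogonal, $\sum_i|\vartheta_i|_1\leq C$ there. Lemma~\ref{lem-operations} now gives (1), and it gives (2) once $C\lambda^{\theta N}\leq\varepsilon$. The statement on supports follows from Lemma~\ref{lem-move} and the choice of $\vartheta_i$.

For (3), let $\varphi$ be the density of $\chi$, and let $H_i$ be the coordinate map of $T_i$ on the plaque of $\chi$. Move each density $(H_i)_*(\vartheta_i\varphi)$ to the central plaque. This produces dipoles of total cost at most $C\lambda^{\theta\tau}a/\delta_0$. Their age $\tau$ is as large as we wish by Lemma~\ref{lem-move}(3). On the central plaque we are left with the density $\psi$ of
\[
\sum_i(H_i)_*(\vartheta_i\varphi\,dv)-\chi(\Sigma)\rho,
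\]
which satisfies $|\psi|_1\leq C\delta_0^{-k}a$. Moreover,
\[
\int\Phi\,\psi\,dv=\int\varphi(v)\Big(\sum_i\vartheta_i(v)\Phi(H_i(v))-\int\Phi\,d\rho\Big)dv .
\]
The bracket is an arbitrarily small multiple of $\Lip(\Phi)$, uniformly in $v$, when the Riemann sum is fine and the moves are accurate. Lemma~\ref{lem-small} with $\delta=1$ completes the proof.
\end{proof}

\section{Recurrence from a strictly invariant family}\label{S3}

The following theorem is the core of the paper. We say that $f$ is \emph{uniformly accessible} if there is an integer $l$ such that, for every $g$ near $f$, any two points are joined by an $su$-path of $g$ with at most $l$ legs, each of length at most $\zeta$. In this section $C$ may depend on $l$.

\begin{thm}\label{thm-key}
Let $f$ have homogeneous isometric center, and suppose that it is topologically mixing and uniformly accessible. Then every $g$ in some $C^{c+6}$-neighborhood of $f$ has non-wandering set $\Omega(g)=M$.
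\end{thm}

\begin{proof}
We shall prove the following statement.

\begin{claim}\label{claim-invariant}
There are $\eta>0$ and $\mathcal U$ such that $\mathcal D_\eta$ is strictly invariant for every $g\in\mathcal U$. Moreover, given $g\in\mathcal U$, a non-empty open set $V$ and $J\in\mathbb N$, there is $p>0$ with the following property. Every member of $\mathcal D_\eta$ can be steered to a member of $\mathcal D_\eta$ so that a mass at least $p$ enters $V$ and is then iterated more than $J$ times without sliding.
\end{claim}

We first deduce the theorem from the claim. Let $U$ be a ball of radius $2\varepsilon$, let $V$ be the concentric ball of radius $\varepsilon$, and choose $J$ with $4\lambda^J/(1-\lambda)<\varepsilon$. Start from $\rho\in\mathcal D_\eta$ and apply the claim indefinitely. Record the position of a random point just before each application of $g$. We obtain a random sequence $z_0,z_1,\dots$ in which $z_{j+1}$ lies within unstable distance $4$ of $g(z_j)$.

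Call an index $i$ \emph{marked} if $z_i\in V$ and $z_{j+1}=g(z_j)$ for $i\leq j<i+J$. Each application of the claim produces a marked index with probability at least $p$. The expected number of marked indices is therefore infinite, and some sequence has two of them, $i<i'$. Take $N>i'+J$ and $z=g^{-N}(z_N)$. Backward contraction along $W^u$ gives
\[
d(g^i(z),z_i)\leq\sum_{j>J}4\lambda^j<\varepsilon,
\]
and the same holds for $i'$. Thus $g^{i'-i}(U)\cap U\neq\emptyset$. As $U$ is arbitrary, $\Omega(g)=M$.
\smallskip

The proof of Claim~\ref{claim-invariant} needs two constructions. For small $\delta>0$, let $n$ be the least integer with
\begin{equation}\label{eq:n}
\lambda^{\theta n}\leq\delta^2 ,
\end{equation}
so that $n\leq C\log(1/\delta)$. We write $\Delta$ for a bound of the form $C\delta^{-o(1)}$, where the exponent is made small by shrinking $\mathcal U$, uniformly in $\delta$. Like $C$, it changes a bounded number of times. By \eqref{eq:onestep} and the chain rule, the maps $g^j_y$ with $|j|\leq n$ are defined on $B(\delta^{1/8})$ and have $C^{k+1}$ norm at most $C(1+o(1))^n\leq\Delta$.

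Fix a smooth weight $\beta$ on $\Sigma$ with $0\leq\beta\leq1$, supported in $B(1)$ and equal to $1$ on $B(1/2)$. The first construction uses a small part of $\mu$ to create an atom and its negative at any prescribed place.

\begin{claim}\label{claim-deliver}
Let $\eta$, $\mathcal U$ and $\delta$ be small. Let $\mu\in\mathcal D_\eta$, $y\in M$ and $m>0$. Let $\chi=\varphi\,dv$ be an atom on the central plaque of $\Sigma_y$, with $\operatorname{supp}\varphi\subset B(\delta)$ and $|\varphi|_\delta\leq m$. Then for some $0<w\leq m\Delta$, the measure $w\beta\mu$ can be steered to $\omega_0+\omega_++\omega_-$, where:
\begin{enumerate}
\item each of $\omega_0$, $\omega_+-\chi$ and $\omega_-+\chi$ has cost $m\Delta\delta^{-1/2}$;
\item the terms of $\omega_0$ lie in $\Sigma^*$;
\item the terms of $\omega_\pm$ have scale at most $\delta^{1/4}$ and lie in $\Sigma_y\cap\{|v|\leq\delta^{1/4}\}$, within stable distance $\lambda^n$ of the central plaque;
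\item the mass of $\omega_++\omega_-$ has a positive lower bound independent of $\mu$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim-deliver}]
Put $q=g^{-n}(y)$, $F=g^n_q$ and $\ell=\delta^{1/4}$. Let $\nu$ be the image of $\beta\mu$ under a standard move from $\Sigma$ to $\Sigma_q$. By Lemma~\ref{lem-operations}, $\nu$ is the sum of the image of $\beta\rho$ and a measure of cost $C\eta$. The image of $\beta\rho$ has a density $\varphi_0$ with $|\varphi_0|_1\leq C$ and $\varphi_0\geq c_0$ on $B(1/4)$, for a uniform constant $c_0>0$.

Let $\varphi_1,\varphi_2,\dots$ be the densities of those remaining atoms of $\nu$ whose scale is at least $\delta$, and put $\sigma=\sum_{i\geq0}\varphi_i$. We have $\sum_{i\geq1}|\varphi_i|_\delta\leq C\eta$. For small $\eta$ it follows that
\begin{equation}\label{eq:sigma}
\sum_{i\geq0}|\varphi_i|_\delta\leq C,\qquad\sigma\geq c_0/2\quad\text{on }B(1/4).
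\end{equation}
The projection of $\nu$ to the coordinate $v$ also has density at least $c_0/2$ on $B(1/4)$. Indeed, dipoles project to zero, and the density of any atom is bounded by its cost.

Choose a weight $b$ on $\Sigma_y$ with $0\leq b\leq1$ and $|b|_\ell\leq C$, supported in $B(\ell)$ and equal to $1$ on $B(\delta)$. Split off $(b\circ F)\nu$ and set
\[
\omega=g^n_*\big((b\circ F)\nu\big).
\]
Return the rest of $w\nu$ to $\Sigma$ by a standard move, and call the result $\omega_0$. By Lemma~\ref{lem-operations}, both $w\omega$ and $\omega_0$ have cost $w\Delta\ell^{-2}=w\Delta\delta^{-1/2}$. The mass of $\omega$ is at least $\delta^c/\Delta$.

Let $\hat\sigma$ be the density of $F_*(\sigma\,dv)$ on $B(\delta)$. By \eqref{eq:sigma}, $|\varphi/\hat\sigma|_\delta\leq m\Delta$. We can therefore choose $w\leq m\Delta$, independent of $\mu$, such that the weight $\vartheta=2\varphi/(w\hat\sigma)$ satisfies $|\vartheta|_\delta\leq1$. Split $w\omega$ into the positive measures
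\[
\omega_\pm=\frac{1\pm\vartheta}{2}\,w\omega=\frac w2\,\omega\pm\frac{\varphi}{\hat\sigma}\,\omega .
\]
It remains to show that $(\varphi/\hat\sigma)\omega-\chi$ has cost $m\Delta$. Since $b=1$ on the support of $\varphi$, the measure $(\varphi/\hat\sigma)\omega$ is obtained by multiplying $\nu$ by $(\varphi/\hat\sigma)\circ F$ and applying $g^n$. We examine the three kinds of terms of $\nu$.

The atoms of scale less than $\delta$ contribute cost $m\Delta$, by Lemma~\ref{lem-operations}. The dipoles contribute cost $m\Delta\delta^{-2}\lambda^{\theta n}\leq m\Delta$, by the same lemma and \eqref{eq:n}. Each $\varphi_i$, $i\geq0$, contributes the density $(\varphi/\hat\sigma)F_*\varphi_i$ on the image of its plaque, and these densities add up to exactly $\varphi$. Moving them to the central plaque gives $\chi$, together with dipoles of scale $\delta$ and age $n$. By \eqref{eq:sigma}, those dipoles have total cost at most $m\Delta\delta^{-2}\lambda^{\theta n}\leq m\Delta$.
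\end{proof}

The second construction removes most of the cost of an atom of small scale. It is the only step of this section that uses accessibility.

\begin{claim}\label{claim-smooth}
Given a small $\eta$, the following holds if $\delta_0$ and $\mathcal U$ are small enough. Let $\mu\in\mathcal D_\eta$. Let $\chi$ be an atom of scale $\delta<\delta_0$ and cost $a$ in $\Sigma\cap\{|v|\leq3\}$, on a plaque $L$ within $\zeta/2$ of the central one. Then for some $w\leq\delta^{1/4}a$, the measure $w\beta\mu$ can be steered to a measure $\xi$ such that $\chi+\xi$ has cost
\[
(\eta a+\delta^{1/4}a,\ \delta^{1/4}a),
\]
with all terms in $\Sigma^*$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim-smooth}]
Let $\chi=\varphi\,dv$ be supported in the ball of radius $\delta$ about $v_0$, and put $m=|\varphi|_\delta=a\delta$. Let $y\in L$ have coordinate $v_0$. In this proof, an \emph{error} is a measure of cost $m\Delta\delta^{-1/2}$.

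We first transport $\chi$ to a nearby point $y'\in L$. Join $y$ to $y'$ by an $su$-path of $g$ given by uniform accessibility. After inserting trivial legs, its corners are $y=y_0,y_1,\dots,y_{2l+1}=y'$, where the legs $[y_{2j},y_{2j+1}]$ are unstable and the others are stable. Let $\chi_i$ be the image of $\chi$ at $y_i$ under the successive holonomies between center leaves, and let $h$ be the total holonomy. By \ref{P2}, $\chi_i$ is supported in $B(2\delta)$ on the central plaque of $\Sigma_{y_i}$, and its density has norm $|\cdot|_{2\delta}$ at most $Cm$.

For each $j$, apply Claim~\ref{claim-deliver} to $\chi_{2j}$. Leave $\omega_-$ at $y_{2j}$ and slide $\omega_+$ to $\Sigma_{y_{2j+1}}$. Up to errors, we now have $-\chi_i$ at every even corner and $\chi_i$ at every odd corner.

The two measures at the ends of a stable leg lie in the single transversal $\Sigma_{y_{2j+1}}$. Up to an error, their sum is the dipole $\chi_{2j+1}-\chi_{2j+2}$. Apply $g^n$ to this sum, and then a standard move back to $\Sigma$. By Lemma~\ref{lem-operations}, errors remain errors, and the dipole ends with cost $m\Delta\delta^{-2}\lambda^{\theta n}\leq m\Delta$. The measures at $y_0$ and $y_{2l+1}$ already lie in $\Sigma^*$. We have thus steered a multiple of $\beta\mu$, with coefficient at most $m\Delta$, to
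\begin{equation}\label{eq:transport}
h_*\chi-\chi+\text{error}.
\end{equation}

Next we average over $y'$. Let $Q$ be a smooth probability density supported in $B(1)$, and write $Q_R(u)=R^{-c}Q(u/R)$. For $R\geq2$, the convolution $\varphi*Q_{R\delta}$ defines an atom of scale $2R\delta$ and cost at most $Ca/R$. Fix $R$ so that this is at most $\eta a/2$.

Given $\varepsilon>0$, choose finitely many points $u_i\in B(R)$ and probabilities $p_i$ such that
\[
\Big|\sum_ip_i\Phi(u_i)-\int\Phi\,Q_R\,du\Big|\leq\varepsilon\Lip(\Phi)
\]
for all Lipschitz $\Phi$. Let $h_i$ be the holonomy obtained above when $y'$ has coordinate $v_0+\delta u_i$. Let $\xi$ be the average of the corresponding measures \eqref{eq:transport} with coefficients $p_i$. Then $\xi$ is steered from $w\beta\mu$ with $w\leq m\Delta$, and
\[
\chi+\xi=\sum_ip_i(h_i)_*\chi+\text{error}.
\]

In the coordinate of $\Sigma$ we have $h_i(v_0)=v_0+\delta u_i$ exactly. By \ref{P1} and \ref{P2}, $Dh_i=I+o(1)+O(R\delta)$ on the ball supporting $\varphi$. Hence
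\[
|h_i(v)-v-\delta u_i|\leq(o(1)+CR\delta)\,\delta
\]
on that ball. It follows that $\psi=\sum_ip_i(h_i)_*\varphi-\varphi*Q_{R\delta}$ satisfies $|\psi|_\delta\leq Cm$ and
\[
\Big|\int\Phi\,\psi\,dv\Big|\leq C(\varepsilon+o(1)+R\delta)\,m\,\delta^{c+1}\Lip(\Phi).
\]
By Lemma~\ref{lem-small}, $\psi\,dv$ is a sum of atoms of total cost at most $CR^c(\varepsilon+o(1)+R\delta)^\gamma a$. This is at most $\eta a/2$ when $\varepsilon$, $\mathcal U$ and $\delta_0$ are small. Finally, $m\Delta\delta^{-1/2}=a\Delta\delta^{1/2}\leq\delta^{1/4}a$ when $\mathcal U$ and $\delta_0$ are small. This bounds both the error and $w$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim-invariant}]
The choices are made in the following order. First take $\eta$ small in terms of the constants $C$. Then take $\delta_0$ and $\mathcal U$ as in Claim~\ref{claim-smooth}, with $\delta_0^{1/4}\leq\eta^3$. Finally take $\mathcal A$ from Lemma~\ref{lem-average} for this $\delta_0$ and $\varepsilon=\eta^3$, shrinking $\mathcal U$ once more.

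Let $\mu=\rho+e\in\mathcal D_\eta$. The measure $e$ and all its dipoles have mass zero. The atoms of $e$ of scale less than $\delta_0$ have total variation at most $C\delta_0\eta$. Hence the masses of the other atoms add up to a number of modulus at most $C\delta_0\eta$. Apply Lemma~\ref{lem-average}, using (1) for the atoms of scale less than $\delta_0$, (2) for the dipoles, and (3) for $\rho$ and the other atoms. We obtain
\[
\mathcal A\mu=\rho+\sum_i\chi_i+e_1,
\]
where the $\chi_i$ are atoms of scale less than $\delta_0$ with total cost at most $C\eta$, and $e_1$ has cost $(C\eta^2,C\eta^3)$.

Apply Claim~\ref{claim-smooth} to $\mu$ and each $\chi_i$, obtaining $w_i$ and $\xi_i$. Then $w=\sum_iw_i\leq C\eta^4<1/2$. Split $\mu$ with the weights $w_i\beta$ and $1-w\beta$. Steer $w_i\beta\mu$ to $\xi_i$, and apply $\mathcal A$ to the remaining part. The result is the probability measure
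\begin{equation}\label{eq:step}
\mathcal A\big((1-w\beta)\mu\big)+\sum_i\xi_i
=\rho+e_1-w\,\mathcal A(\beta\mu)+\sum_i(\chi_i+\xi_i).
\end{equation}
Here $w\mathcal A(\beta\mu)$ has cost $Cw$, and the last sum has cost $(C\eta^2,C\eta^4)$. So \eqref{eq:step} differs from $\rho$ by a measure of cost $(C\eta^2,C\eta^3)$, with terms in $\Sigma^*$. Since $C$ does not depend on $\eta$, the family is strictly invariant if $\eta\leq1/(2C)$.

Now let $g$, $V$ and $J$ be given, and pick $y\in V$. Apply Claim~\ref{claim-deliver} at $y$ with $\chi=0$. Take $\delta$ so small that $\omega_++\omega_-$ is supported in $V$ and $n>J$. Apply $g^n$ to $\omega_++\omega_-$ and return it to $\Sigma$ by a standard move. Add these branches to \eqref{eq:step}, increasing $w$ by at most $m\Delta$. The additional cost is $m\Delta\delta^{-1/2}$. With $\delta$ fixed, choose $m$ so small that $w$ stays below $1$ and this cost is less than $\eta^2/2$. The result still belongs to $\mathcal D_\eta$, and Claim~\ref{claim-deliver}(4) provides $p>0$ independent of $\mu$.
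\end{proof}

This completes the proof of Theorem~\ref{thm-key}.
\end{proof}

\section{Accessibility under perturbation}\label{S4}

We now show that the uniformity assumed in Theorem~\ref{thm-key} is automatic. The argument follows the use of achievable curves by Burns and Wilkinson \cite{BW99} for compact group extensions, and Goto's proof \cite{G69} of Yamabe's theorem on arcwise connected subgroups.

\begin{thm}\label{thm-access}
An accessible diffeomorphism with homogeneous isometric center is uniformly accessible.
\end{thm}

\begin{proof}
We describe $su$-paths by their corners and subdivide legs when necessary, so that all legs are shorter than $\zeta/2$. The paths from a given point then form a countable union of separable topological manifolds. Until the last two paragraphs, all paths are paths of $f$.

By the local product structure, every point $z$ near $y$ is reached in a unique way from a point $y\cdot t$, with $t$ small, by a short stable leg followed by a short unstable leg. The map $\pi_y:z\mapsto t$ is continuous and open.

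Call a curve $\sigma:[0,1]\to G$ starting at the identity \emph{achievable} if there is a continuous family of $su$-paths from $y$ to $y\cdot\sigma(s)$, $s\in[0,1]$. Recall that $G$ maps $su$-paths to $su$-paths. Together with accessibility, this shows that the notion does not depend on $y$. It also shows that achievable curves are closed under pointwise products and inverses. They are clearly closed under reparametrizations fixing $0$. Their uniform closure $\mathcal C$ has the same three properties.

Let $\mathfrak a$ be the set of $X\in\mathbb R^c$ such that $s\mapsto\exp(sX)$ belongs to $\mathcal C$. Concatenating $N_j$ copies of a curve gives the following fact.
\begin{itemize}
\item[$(*)$] If $\sigma_j\in\mathcal C$ tend uniformly to the identity and $N_j\log\sigma_j(1)\to X$ for some integers $N_j\to\infty$, then $X\in\mathfrak a$.
\end{itemize}
By $(*)$ and the product and commutator formulas, $\mathfrak a$ is a Lie subalgebra. Let $A$ be the corresponding small local subgroup. Every curve in $A$ starting at the identity belongs to $\mathcal C$, since it can be approximated by piecewise exponential curves.

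Conversely, every achievable curve $\sigma$ that stays close to the identity lies in $A$. To see this, take a linear complement $\mathfrak b$ of $\mathfrak a$ and write $\sigma(s)=a(s)\exp b(s)$, with $a(s)\in A$ and $b(s)\in\mathfrak b$. Then $\exp b\in\mathcal C$. If $b$ were not identically zero, we could stop it at the first time that $|b|=1/j$ and apply $(*)$ along a subsequence. This would give a unit vector in $\mathfrak a\cap\mathfrak b$, which is impossible.

Consider now an $su$-path from $x$ with endpoint $y$. Deform it slightly, and apply $\pi_y$ to the moving endpoint. The resulting curve is achievable. Hence the endpoints of all nearby paths lie in $\pi_y^{-1}(A)$. If $\mathfrak a\neq\mathbb R^c$, this set is nowhere dense, and by separability the accessibility class of $x$ is meager. Since that class is $M$, we conclude that $\mathfrak a=\mathbb R^c$.

Take a basis $X_1,\dots,X_c$ of short vectors, and achievable curves $\sigma_i$ very close to $s\mapsto\exp(sX_i)$. Follow the paths from $x$ to $x\cdot\sigma_1(s_1)\cdots\sigma_c(s_c)$ by an arbitrary short stable leg and an arbitrary short unstable leg. This gives a continuous family of $su$-paths, parametrized by a cube of dimension $\dim M$, whose endpoint map is as close as we wish to a fixed topological embedding. For $g$ near $f$, replace each corner in turn by its projection to the local strong leaf of $g$ through the previous new corner. We obtain a family of $su$-paths of $g$ with a uniformly close endpoint map. By degree theory, its image contains a ball $W$ independent of $g$.

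Finally, each $y\in M$ is joined to the center of $W$ by an $su$-path of $f$. Continuing this path joins every point near $y$ to $W$, for every $g$ near $f$. By compactness, for all $g$ near $f$ every point is joined to $x$ with a bounded number of legs.
\end{proof}

The last ingredient is the following classical result.

\begin{thm}[Brin {\cite{B75}}, see also {\cite{RRU07}}]\label{thm-brin}
An accessible partially hyperbolic diffeomorphism $g$ of $M$ with $\Omega(g)=M$ is transitive.
\end{thm}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Theorem~\ref{thm-access}, $f$ is uniformly accessible. In particular every $g$ near $f$ is accessible. By Theorem~\ref{thm-key}, $\Omega(g)=M$ for every $g$ in a $C^{c+6}$-neighborhood of $f$. Such a $g$ is transitive by Theorem~\ref{thm-brin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
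For (1), split the Lie algebra of $H$ as $\mathfrak h^-\oplus\mathfrak h^0\oplus\mathfrak h^+$, according to whether the eigenvalues of $\mathrm{Ad}(a)$ have modulus less than, equal to or greater than one. Let $G$ be the connected subgroup with Lie algebra $\mathfrak h^0$, acting on the right, and put $\alpha(t)=a^{-1}ta$. The derivative of $\alpha$ is diagonalizable with eigenvalues of modulus one, so it preserves an inner product. Thus the translation has homogeneous isometric center. The subalgebra generated by $\mathfrak h^-$ and $\mathfrak h^+$ is a non-zero ideal, hence the whole algebra, and this gives accessibility. Mixing follows from the Howe--Moore theorem \cite{HM79}.

For (2), take for $G$ the structure group, or its product with the flow direction $\mathbb R$, and let $\alpha$ be the identity. The map preserves a smooth volume and is center bunched and accessible. By \cite{BW10} it has the Kolmogorov property, and so it is topologically mixing. In both cases Theorem~\ref{thm-main} applies.
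\end{proof}

\end{document}
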